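# Deterministic (1+ε)f-Approximate Dynamic Set Cover in O(f/ε) Amortized Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains a (1+ε)f-approximate minimum-cost set cover under element insertions and deletions in O(f/ε) amortized time per update, where f is the maximum frequency of an element. The bound does not depend on the number of elements, the number of sets, or the costs. For fixed ε it is optimal. The same bounds hold for fractional b-matching in hypergraphs of rank f.

## 1. Introduction

We are given m sets, where set s has an integer cost $c_s\in[1,C]$. The universe is initially empty. An update either deletes an element, given by a pointer, or inserts a new element e together with the list $S(e)$ of sets containing it, where $1\le |S(e)|\le f\le m$. At most n elements are present at any time. The goal is to maintain a cheap family of sets covering all present elements.

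We use the standard word RAM with multiplication and division, with word length $\omega=\Omega(\log(mnC/\varepsilon))$. In particular, a cost fits in O(1) words.

### Previous results

Bhattacharya, Henzinger and Italiano [BHI] maintained an $O(f^2)$-approximation in $O(f\log(m+n))$ amortized time for polynomially bounded costs. Their result covers both set cover and fractional hypergraph b-matching. The table lists later progress. Bounds are deterministic, amortized, and for weighted instances unless noted.

| Reference | Ratio | Update time | Notes |
|---|---|---|---|
| [BHI] | $O(f^2)$ | $O(f\log(m+n))$ | polynomial costs |
| [GKKP], [BCH] | $O(f^3)$ | $O(f^2)$ | [BCH] unweighted |
| [BK] | $2+\varepsilon$ | $O(1/\varepsilon^2)$ | $f=2$, unweighted |
| [AAGPS] | $(1+\varepsilon)f$ | $O(f^2\log n/\varepsilon^5)$ | randomized, unweighted |
| [BHN] | $(1+\varepsilon)f$ | $O(f\log(Cn)/\varepsilon^2)$ | |
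| [BHNW] | $(1+\varepsilon)f$ | $O(f^2/\varepsilon^3+f\log C/\varepsilon^2)$ | |
| [AS] | $f$ | $O(f^2)$ | randomized, unweighted |
| [SUZ] | $(1+\varepsilon)f$ | $O(f\log n/\varepsilon^2)$ | worst case |
| [BSZ] | $(1+\varepsilon)f$ | $O(f\log f/\varepsilon+f/\varepsilon^3+f\log C/\varepsilon^2)$ | |
| [BSZ] | $(1+\varepsilon)f$ | $O(f\log^*f/\varepsilon^2+f/\varepsilon^3+f\log C/\varepsilon^2)$ | randomized |
| **This paper** | $(1+\varepsilon)f$ | $O(f/\varepsilon)$ | |

More recent work [SU, R1, R2] concerns worst-case recourse. For example, [R1] obtains an O(log n)-approximation with constant recourse and O(f log n) update time.

Bukov, Solomon and Zhang [BSZ, Question 1.1 and the discussion after it] ask for a ratio approaching f with update time O(f). Their results leave a gap even for unit costs and randomized algorithms.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1]$ there is a deterministic algorithm that explicitly maintains a set cover of cost at most $(1+\varepsilon)f$ times the optimum of the LP relaxation. After $O(m+1/\varepsilon)$ initialization time, it processes any T updates in $O(Tf/\varepsilon)$ time and makes $O(T/\varepsilon)$ changes to the cover.

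Compared with [BSZ], Theorem 1:

- removes the factors $\log f$ and $\log^* f$, without randomization;
- removes the $\log C$ term, so for polynomially bounded costs and fixed ε the time drops from O(f log n) to O(f);
- improves the dependence on $1/\varepsilon$ from cubic to linear.

For f = 2 it gives a (2+ε)-approximate weighted vertex cover in O(1/ε) time, which improves on [BK] even for unit costs.

The linear dependence on f is necessary. If one set costs 1 and all others cost more than 2f, then the first insertion already requires deciding whether the cheap set occurs in an unsorted list of length f. For constant f, a ratio $f-\Omega(1)$ is hard under the Unique Games Conjecture [KR].

We also improve the fractional matching theorem of [BHI].

**Theorem 2.** A $(1+\varepsilon)f$-approximate maximum fractional b-matching in a hypergraph of rank f can be maintained deterministically under edge insertions and deletions in $O(f/\varepsilon)$ amortized time.

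Our bounds are amortized. We do not improve the known worst-case bounds, the bounds for O(log n)-approximation, or those for integral b-matching.

### Ideas and credit

From [BHN] we take lazy deletion, rebuilding only the heaviest levels, and water-filling. From [BSZ] we take the idea of inserting an element with a deliberately small dual weight and charging later work to a shrinking gap. Paying for weight decreases with the excess created by insertions goes back to [BK, BHNW].

The main new ingredient concerns rounding. Those algorithms round dual weights to powers of $1+\varepsilon$, so a weight ratio of f spans $\Theta(\log f/\varepsilon)$ levels. We round on a grid whose ratio may be as large as $1+\varepsilon f$, and let each element pay its rounding loss to *one* of its sets. This resembles the exclusive charging in the analysis of the greedy algorithm. An element of weight w then pays at most $fw+\varepsilon fw$ in total, so the approximation ratio is preserved. For fixed ε, a weight ratio of f now spans only O(1) levels.

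The second ingredient is a simple eviction rule for overloaded sets. We analyze it with a fractional knapsack potential that is independent of the scale of the costs.

Sections 2–5 hold for arbitrary positive real costs. The machine model is used only in Section 6.

## 2. Tokens and invariants

### The grid

Let δ be the power of two in $(\varepsilon/20,\varepsilon/10]$. Then $\delta\le1/16$. Define a base $B\ge2$ and a grid V as follows.

- If $\delta f\ge1$, let B be the largest power of two that is at most $1+\delta f$, and let $V=\{B^i:i\in\mathbb Z\}$.
- If $\delta f<1$, let $B=2$ and $V=\{(1+j\delta)2^i: i,j\in\mathbb Z,\ 0\le j<1/\delta\}$.

In both cases V contains every power of B. For $x>0$, let $\lfloor x\rfloor_V$ be the largest grid value that is at most x. For $v\in V$, let $v^+$ be the next larger grid value, and call $\ell(v)=\lceil\log_B v\rceil$ the *level* of v. Higher levels are heavier. In both cases

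$$v^+\le(1+\delta f)v,\qquad v^+\le Bv,\qquad B^{\ell(v)}/2<v\le B^{\ell(v)}.\tag{1}$$

Let h be the least integer with $B^h\ge 8f/\delta$. Since $f<2B/\delta$ and $B\ge 2$,

$$h\le5+2\log_2(1/\delta).\tag{2}$$

### Tokens

A *token* of an element e has a weight $w\in V$ and level $\ell(w)$. It *pays* w to every set in $S(e)$, except that at most one of these sets may receive a different amount in $[w,w^+]$. A token that pays exactly w to each of its sets is *plain*. By (1),

$$\text{a token of weight } w \text{ pays at most } (1+\delta)fw \text{ in total.}\tag{3}$$

A token is either *live* or a *ghost*. Turning a live token into a ghost leaves its payments in place. *Erasing* a token removes them.

We use the following notation.

- W and D are the total weights of all live tokens and of all ghosts, respectively.
- $Y_s$ is the total weight of the live tokens paying s.
- $P_s$ is the total payment to s from all tokens, including ghosts. Thus $Y_s\le P_s$.
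- $P_s(i)$ is the payment to s from tokens of level at most i.

A set is *tight* if $P_s\ge c_s$. Its *threshold* is

$$\tau(s)=\min\{i:P_s(i)\ge c_s\},$$

with $\tau(s)=\infty$ if s is not tight. Creating a token never increases a threshold.

### Invariants

The following hold between updates.

**(I1)** Every token paying s has weight at most $2c_s$.

**(I2)** Every present element e has exactly one live token, whose weight is denoted $w_e$, and there are no other live tokens. The element has an integer *label* $t_e$ and a *witness* $\sigma(e)\in S(e)$ such that

$$\tau(\sigma(e))\le t_e\qquad\text{and}\qquad 0\le t_e-\ell(w_e)\le h.$$

We call $t_e-\ell(w_e)$ the *gap* of e.

**(I3)** $Y_s\le(1+2\delta)c_s$ for every set s.

**(I4)** $D\le2\delta W$, and there are no more ghosts than live tokens.

A tight set s is paid by some token of level exactly $\tau(s)$. Hence (I1) and (1) imply

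$$B^{\tau(s)}<4c_s\quad\text{for every tight set } s.\tag{4}$$

The algorithm's output is the family of all witnesses.

**Lemma 3.** Under the invariants, the output is a cover of cost at most $(1+\varepsilon)f$ times the LP optimum.

*Proof.* By (I2), the output is a cover consisting of tight sets. By (3) and (I4), its cost is at most

$$\sum_sP_s\le(1+\delta)f(W+D)\le(1+\delta)(1+2\delta)fW.$$

By (I3), the values $y_e=w_e/(1+2\delta)$ satisfy $\sum_{e\in s}y_e\le c_s$ for all s. By weak duality, $W/(1+2\delta)$ is at most the LP optimum. Finally, $(1+\delta)(1+2\delta)^2\le1+6\delta\le1+\varepsilon$. ∎

## 3. The algorithm

Ties are broken arbitrarily. Let $g_k$ and $a_k$ be the numbers of ghosts and of live tokens, respectively, whose level is at least k.

**Insert(e).**

1. Call Place(e).
2. While some set s has $Y_s>(1+2\delta)c_s$, perform an *eviction*: choose a live token of highest level among those paying s, turn it into a ghost, and call Place on its element.
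3. Call Cleanup.

**Delete(e).** Turn the live token of e into a ghost and call Cleanup.

**Place(e).** For each $s\in S(e)$, compute

$$q_s=\begin{cases}B^{\tau(s)-h}&\text{if } s \text{ is tight},\\ (1+\delta)c_s-P_s&\text{otherwise.}\end{cases}$$

Let $s^*$ minimize $q_s$. Create a live token for e of weight $w=\lfloor q_{s^*}\rfloor_V$ that pays $q_{s^*}$ to $s^*$ and w to its other sets. Set $\sigma(e)=s^*$ and $t_e=\ell(w)+h$.

**Cleanup.** While (I4) fails, find the largest k with $g_k>\delta a_k$ and call Rebuild(k).

**Rebuild(k).** Let $v_0=B^{k-1}$, and let R be the set of present elements with $t_e\ge k$. Throughout, $r_s$ denotes the current value of $c_s-P_s$.

1. Erase all ghosts of level at least k. Replace each live token of level at least k by a plain live token of weight $v_0$.

2. Consider the elements $e\in R$ one at a time. Skip e if some set in $S(e)$ is tight. Otherwise erase its live token, and then let $s^*\in S(e)$ minimize $r_s$.
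   - If $r_{s^*}\le v_0$, give e a live token of weight $\lfloor r_{s^*}\rfloor_V$ that pays $r_{s^*}$ to $s^*$.
   - Otherwise give e a plain live token of weight $v_0$.

3. Give every $e\in R$ that now lies in a tight set such a set as its witness, and set $t_e=k-1$. Let U consist of the other elements of R. Erase their live tokens.

4. Let $d_s$ denote the current number of elements of U in s. While $U\ne\emptyset$:
   - Among sets with $d_s>0$, choose $s^*$ minimizing the *key* $\lfloor r_s/d_s\rfloor_V$. Let v be its key.
   - Give each element of U in $s^*$ a live token of weight v. Choose their payments to $s^*$ in $[v,v^+]$ so that they sum to $r_{s^*}$.
   - Give these elements witness $s^*$ and label $\ell(v)$, and remove them from U.

The payments in Step 4 exist because $d_{s^*}v\le r_{s^*}<d_{s^*}v^+$. We choose them by starting all at v and raising them one at a time, each to at most $v^+$, until the sum is correct.

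## 4. Correctness of the subroutines

**Lemma 4.** Suppose (I1) holds, and (I2) holds except that e has no live token. Then both hold after Place(e).

*Proof.* If $s\in S(e)$ is tight, then (4) gives

$$0<q_s<4c_s/B^h\le\delta c_s.\tag{5}$$

If s is not tight, then $\delta c_s<q_s\le(1+\delta)c_s$. The new weight w is at most every $q_s$, so (I1) is preserved.

No threshold increases, so (I2) is preserved for the other elements. The gap of e is h. It remains to show $\tau(s^*)\le t_e$.

If $s^*$ was tight, then $q_{s^*}$ is a power of B. Thus $w=q_{s^*}$, and $t_e$ equals the old threshold of $s^*$.

If $s^*$ was not tight, it now has $P_{s^*}=(1+\delta)c_{s^*}$ and is tight. By (1),

$$w>\frac{q_{s^*}}{1+\delta f}>\frac{\delta c_{s^*}}{2f}.$$

Using (4) in the new state, we get $B^{t_e}\ge B^hw>4c_{s^*}>B^{\tau(s^*)}$. ∎

**Lemma 5.** If (I4) fails, there is a largest k with $g_k>\delta a_k$, and some ghost has level exactly k.

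*Proof.* Suppose $g_k\le\delta a_k$ for all k. Taking k small shows that there are no more ghosts than live tokens. Moreover, $B^i=\sum_{k\le i}(B^k-B^{k-1})$, so (1) gives

$$D\le\sum_k(B^k-B^{k-1})g_k\le\delta\sum_k(B^k-B^{k-1})a_k=\delta\sum_eB^{\ell(w_e)}\le2\delta W.$$

Thus (I4) holds, a contradiction.

Since $g_k=0$ for large k, a largest valid k exists. It satisfies $g_{k+1}\le\delta a_{k+1}\le\delta a_k<g_k$, so some ghost has level k. ∎

**Lemma 6.** Suppose (I1)–(I3) hold when Rebuild(k) is called. Then the call is well defined and creates no ghosts. Afterwards:

- **(a)** for every set s, either $Y_s\le c_s$, or no element of s has a larger weight than before;
- **(b)** (I1)–(I3) hold;
- **(c)** the sum of all gaps has decreased by at least $|R|-a_k$, where $a_k$ is measured before the call.

*Proof.* We first record the effect of each step.

*Step 1.* No weight increases, and no payment from a level below k is removed. Afterwards every token has weight at most $v_0$.

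*Step 2.* Suppose a token of e, of weight $w\le v_0$, is replaced. No set in $S(e)$ was tight, so after the erasure $r_{s^*}>w$. The new weight is $\min\{\lfloor r_{s^*}\rfloor_V,v_0\}$, which lies in $[w,v_0]$. Each set $s\in S(e)$ receives at most $r_{s^*}$, so afterwards $P_s\le c_s$. In the first alternative of Step 2, the set $s^*$ becomes tight.

Step 2 never changes the payments to a tight set. Hence an element that is skipped, or that takes the first alternative, is not in U. Every element of U therefore ends Step 2 with a plain token of weight $v_0$. All weights are still at most $v_0$, so every tight set has threshold at most $k-1$.

*Steps 3 and 4.* These steps change payments only to sets that meet the initial U. None of these sets is tight at the end of Step 2. Therefore, after the erasures in Step 3, each satisfies $r_s>d_sv_0$.

Suppose that at the start of an iteration of Step 4, all these sets satisfy $r_s\ge d_sv'$ for some $v'\in V$. Then the chosen key v is at least $v'$. By its minimality, all these sets satisfy $r_s\ge d_sv$. The iteration makes $r_{s^*}=d_{s^*}=0$. For any other set, each served element in it lowers $r_s$ by v and $d_s$ by one. So $r_s\ge d_sv$ still holds afterwards.

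By induction, the chosen keys are nondecreasing and at least $v_0$, and these sets always satisfy $P_s\le c_s$. After an iteration with key v, the chosen set $s^*$ is tight and every existing token has weight at most v. Hence $\tau(s^*)\le\ell(v)$. The payments to $s^*$ do not change again during the call.

*Proof of (a), (I1) and (I3).* Step 1 only lowers weights. Every set whose payments change after Step 1 ends with $Y_s\le P_s\le c_s$. All three statements follow.

*Proof of (I2) and (c).* Let $e\notin R$. Its token has level at most $t_e<k$ and is untouched. Its witness still has threshold at most $t_e$ after Step 1. Being tight, that witness is not modified afterwards. So e still satisfies (I2), with the same gap.

For $e\in R$, we showed above that the new witness has threshold at most the new label. If e is served in Step 4, its new gap is 0. Otherwise its new label is $k-1$, and there are two cases.

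- Its old level was at least k. It received weight $v_0$ in Step 1, and Step 2 kept this weight. Its new gap is 0.
- Its old level was below k. Its level did not decrease and is at most $k-1$, while its label decreased. Its gap is therefore nonnegative and smaller by at least 1.

This proves (I2) and shows that no gap increases.

By (I2) before the call, all $a_k$ elements of old level at least k belong to R. Each of the other $|R|-a_k$ elements of R had gap at least 1. Its gap decreased by at least 1, whether or not it was served in Step 4. This proves (c). ∎

## 5. Counting the work

For a set s, let

$$\Phi_s=\min\Big\{\sum_xu_x\ :\ 0\le u_x\le1,\ \ \sum_x(1-u_x)w_x\le(1+\delta)c_s\Big\},$$

where x ranges over the live tokens paying s, and $w_x$ is the weight of x. This is the fractional number of tokens that must be removed to bring the live weight of s down to $(1+\delta)c_s$. Let $\Phi=\sum_s\Phi_s$.

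Removing a live token or lowering its weight cannot increase $\Phi_s$. Also, $\Phi_s=0$ whenever $Y_s\le(1+\delta)c_s$. Consequently, turning a token into a ghost never increases any $\Phi_s$. By Lemma 6(a), neither does a call to Rebuild.

**Lemma 7.**

- **(a)** A call to Place increases Φ by at most δ/4.
- **(b)** In an eviction, turning the chosen token into a ghost decreases Φ by at least δ/2.

*Proof.* (a) Let w be the new weight, and fix $s\in S(e)$. If s was not tight, its new live weight is at most $P_s+q_s=(1+\delta)c_s$, with $P_s$ measured before the call. So $\Phi_s=0$ afterwards.

Suppose s was tight with threshold τ. Call an old live token paying s *heavy* if its level is at least τ. Each heavy token weighs more than $B^\tau/2$. The other old live tokens paying s weigh at most $P_s(\tau-1)<c_s$ in total.

Take an optimal vector u for the old $\Phi_s$, and give the new token coordinate 0. Increase the coordinates of heavy tokens until either an additional weight w has been removed or all these coordinates equal 1. In the first case the vector is clearly feasible. In the second case the remaining weight is less than $c_s+w$, which is at most $(1+\delta)c_s$ by (5), so it is again feasible. The objective has increased by at most

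$$2w/B^\tau\le2/B^h\le\delta/(4f).$$

Summing over $s\in S(e)$ proves (a).

(b) Let s be the overloaded set and x the chosen token. Any feasible vector removes weight more than $\delta c_s$, and each token weighs at most $2c_s$. Hence $\Phi_s\ge\delta/2$.

Take an optimal vector u and drop the token x. This lowers the objective by $u_x$ and frees capacity $(1-u_x)w_x$. Since x has the highest level, (1) shows that every other live token paying s weighs at most $2w_x$. We can therefore lower the other coordinates by a total of $(1-u_x)/2$, or until all are zero, and remain feasible.

As $u_x+(1-u_x)/2\ge1/2$, the new optimum is at most $\max\{0,\Phi_s-1/2\}$. The decrease is at least $\min\{\Phi_s,1/2\}\ge\delta/2$. No other set's potential increases. ∎

**Lemma 8.** Every update terminates and restores (I1)–(I4). Over any T updates:

- there are at most 2T calls to Place;
- at most T ghosts are created;
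- there are at most T calls to Rebuild;
- the sum of $|R|$ over all calls to Rebuild is at most $T/\delta+2hT=O(T/\varepsilon)$.

*Proof.* We argue by induction over the updates. Lemma 4 preserves (I1) and (I2) throughout the eviction loop.

Suppose I insertions and X evictions have been performed so far, each including its call to Place. Since Φ starts at zero, Lemma 7 gives

$$0\le\Phi\le(I+X)\delta/4-X\delta/2.$$

Thus $X\le I$. In particular, the eviction loop terminates, and (I3) holds when it does. Turning a deleted element's token into a ghost also preserves (I1)–(I3).

By Lemmas 5 and 6, each call to Rebuild preserves (I1)–(I3), erases at least one ghost, and creates none. So Cleanup terminates, and then (I4) holds.

There are $I+X\le2T$ calls to Place. Ghosts arise only from deletions and evictions, so at most $(T-I)+X\le T$ are created. This also bounds the number of calls to Rebuild.

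Rebuild(k) erases $g_k>\delta a_k$ ghosts. Hence the sum of $a_k$ over all calls is at most $T/\delta$.

The sum of all gaps starts at zero and is nonnegative. It increases only in Place, by at most h per call. By Lemma 6(c), the sum of $|R|-a_k$ over all calls is at most $2hT$. Adding the two bounds and applying (2) finishes the proof. ∎

Witnesses are assigned only in Place and to elements of R. The output therefore undergoes $O(T/\varepsilon)$ changes.

## 6. Implementation

We show that creating a token, erasing one, or turning one into a ghost takes O(f) time. We then show that a call to Rebuild, including the search for k, takes $O(f(g_k+|R|)+1/\delta)$ time.

### Range and precision

**Lemma 9.** All levels and labels lie in a fixed interval of $O(\omega)$ integers. All weights, payments and their sums can be represented exactly in O(1) words.

*Proof.* At the start of an update there are at most 2n tokens, by (I4). After the first Place of an insertion, $\Phi\le fn$. Each eviction, including its Place, lowers Φ by at least δ/4. Rebuild never raises the number of tokens. So there are never more than

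$$2n+1+4fn/\delta\le N:=5fn/\delta$$

tokens.

By (1), a token of level at most i pays at most $B^{i+1}$ to any one set. A tight set therefore satisfies $1\le c_s\le NB^{\tau(s)+1}$. Whenever (I2) holds for e, we have $\ell(w_e)\ge\tau(\sigma(e))-h$, and hence

$$B^{\ell(w_e)}\ge1/(NB^{h+1}).$$

The same bound holds for ghosts, since each was once such a live token.

During Rebuild(k), the integer k is the level of a ghost. Each new weight is at least the smaller of $B^{k-1}$ and the element's old weight. Thus every level i that occurs satisfies $B^i\ge1/(NB^{h+2})$.

All weights are at most 2C, and a label exceeds its element's level by at most h. Since $B\le2f$ and $B^h<8fB/\delta$, the number of relevant levels and labels is $O(\log(nCf/\delta))=O(\omega)$.

Let $i_0\le0$ be the lower end of this interval. Every relevant grid value, every $c_s$, and every $\delta c_s$ is an integer multiple of $\delta B^{i_0-1}$, which is a power of two. Payments are obtained from these numbers by additions and subtractions. Fixed-point numbers with $O(\omega)$ bits therefore suffice. ∎

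The most significant set bit of a word can be found in constant time [FW]. With shifts and integer division, this computes $\ell(v)$, $v^+$, rounding to V, and the index of a grid value in constant time. By Lemma 9, any set of levels is a bitmap of O(1) words. Its maximum, and the predecessor or successor of any level in it, can thus be found in constant time.

### Stored data

For each set s we store:

- $P_s$, $Y_s$, and the number of elements whose witness is s;
- for each level, the total payment to s from that level and a doubly linked list of the live tokens of that level paying s;
- bitmaps of the levels with nonzero payment and of those with a nonempty list;
- if s is tight, $\tau(s)$ and $P_s(\tau(s))$.

Globally we store W, D, the total token counts, the list of sets violating (I3), and the list of witnesses. We also store lists and counts of live tokens and ghosts by level, and lists of elements by label, with bitmaps of the nonempty lists. Every object keeps pointers to its list positions.

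An array cell is initialized when its bit is set, so initialization takes O(1) time per set. Apart from the thresholds, a token operation clearly updates these data in O(1) time for each set the token pays.

### Maintaining thresholds

Turning a token into a ghost changes no threshold.

Payments to tight sets are erased only in Step 1 of Rebuild. We perform all erasures of that step before creating its new tokens. An affected set with threshold at least k becomes non-tight. A set with threshold below k keeps both $\tau(s)$ and $P_s(\tau(s))$.

Now suppose a new token of level j pays p to s, and s is tight afterwards. By (1), $p\le B^{j+1}$. Let $\tau_0$ be the old threshold if s was already tight, and the highest level now paying s otherwise. In both cases the new value of $P_s(\tau_0)$ is available in constant time. We find the new threshold $\tau_1\le\tau_0$ by walking down from $\tau_0$ through the levels with nonzero payment.

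This walk takes O(1) steps. Before the addition, $P_s(\tau_0-1)<c_s$. If $\tau_1<\tau_0$, it follows that $j\le\tau_1$, and that after the addition

$$P_s(\tau_0-1)-P_s(\tau_1)<(c_s+p)-c_s\le B^{j+1}.$$

A token of level at least $j+2$ pays more than $B^{j+2}/2\ge B^{j+1}$. So the only level strictly between $\tau_1$ and $\tau_0$ that can have nonzero payment is $j+1$.

Every token operation therefore takes O(f) time. So does each call to Place and each eviction.

### Rebuilding

To find k, scan the nonempty levels from the top while accumulating the two counts. By Lemma 5, the first level with $g_k>\delta a_k$ is the required one. The scan visits at most $g_k+a_k\le g_k+|R|$ levels. The label lists yield R in $O(|R|+1)$ time. Steps 1–3 then take $O(f(g_k+|R|))$ time.

For Step 4, build the list of elements of U in each set that meets U. This takes $O(f|U|)$ time. Keep the sets with $d_s>0$ in buckets indexed by their keys. All keys lie in $[v_0,C]$, and each level contains at most $1/\delta$ grid values. There are thus $O(\omega/\delta)$ buckets, and the bitmap of nonempty buckets occupies $O(1/\delta)$ words.

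By the proof of Lemma 6, the minimum key never decreases. All searches for the minimum therefore make a single forward pass over this bitmap, with O(1) extra work per iteration. Each set is chosen at most once, so its list is scanned at most once. Serving an element changes at most f keys, each in constant time. Step 4 takes $O(f|R|+1/\delta)$ time and leaves all buckets empty for the next call.

### Proof of Theorem 1

Lemmas 3 and 8 give the approximation guarantee. The bound on changes to the cover was shown at the end of Section 5. Initialization takes $O(m+1/\delta)$ time. By Lemma 8, the time for T updates is

$$O(fT)+\sum_{\text{rebuilds}}O\big(f(g_k+|R|)+1/\delta\big)=O\big(fT(1/\delta+h)\big)=O(fT/\varepsilon).\qquad∎$$

## 7. Fractional hypergraph b-matching

The problem of [BHI] is

$$\max\sum_ex_e\quad\text{subject to}\quad\sum_{e\ni v}x_e\le c_v\ \text{ for all vertices } v,\qquad0\le x_e\le\mu,$$

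where each edge has at most f vertices. As before, $c_v$ and μ are positive integers, after scaling, that fit in O(1) words. The dual is

$$\min\sum_vc_vy_v+\mu\sum_ez_e\quad\text{subject to}\quad z_e+\sum_{v\in e}y_v\ge1\ \text{ for all edges } e,\qquad y,z\ge0.$$

**Proof of Theorem 2.** Treat each edge as an element and each vertex v as a set of cost $c_v$. Give each present edge one additional private set of cost μ. Private sets come from a fixed pool and are returned when their edges are deleted. Run the algorithm with frequency bound $f'=f+1\le2f$. Its amortized update time is $O(f/\varepsilon)$.

By (I3), the values $x_e=w_e/(1+2\delta)$ are feasible.

For the analysis, set $y_v=1$ for each tight vertex, and $z_e=1$ for each present edge with no tight vertex. Set all other dual variables to zero. This is a feasible dual solution. If $z_e=1$, then the private set of e is tight by (I2). The dual objective is therefore the cost of a family Q of tight sets: the tight vertices together with these private sets.

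A live token pays at most f members of Q, because if its private set is in Q then none of its vertices is. A ghost pays at most $f'$ members. By (1), (3) and (I4), the dual objective is at most

$$(f+\delta f')W+(1+\delta)f'D\le\big(1+2\delta+4\delta(1+\delta)\big)fW\le(1+7\delta)fW.$$

We have $W=(1+2\delta)\sum_ex_e$. Since $\delta\le1/16$, we also have $(1+7\delta)(1+2\delta)\le1+10\delta\le1+\varepsilon$. By weak duality, the optimum is at most $(1+\varepsilon)f\sum_ex_e$. ∎
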